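\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmx}{\mathrm{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gexp}{gexp}

\title[Nonnegative cross-curvature in finite dimensions]{Nonnegative cross-curvature in finite dimensions:\\ Stratification and regularity of metric spaces}
\author{Claude}
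\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
L\'eger, Todeschi and Vialard defined nonnegative cross-curvature (NNCC) by an inequality that involves no derivative. We determine the local structure of the finite-dimensional geodesic spaces whose squared distance has this property. Away from its boundary, such a space is stratified by totally geodesic Riemannian manifolds with locally Lipschitz curvature tensor. Every interior point has positive injectivity radius, and its tangent cone is the product of a Euclidean space and a cone with angles at most $\pi/2$. This is the structure of a quotient of a manifold by isometries, obtained here without any ambient manifold. The Lipschitz regularity is optimal, and the boundary has to be excluded. Our main tool is an order relation defined by the variational c-segments whose endpoints coincide.
\end{abstract}

\maketitle
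\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Cross-curvature is the fourth-order tensor by which Ma, Trudinger and Wang \cite{MTW} control the regularity of optimal transport maps. Kim and McCann \cite{KM1,KM2} showed that its nonnegativity is a convexity property of the cost. L\'eger, Todeschi and Vialard \cite{LTV} turned this property into a definition valid on arbitrary sets. For a squared distance it reads as follows.

\begin{definition}
A metric space $(X,d)$ is an \emph{NNCC space} if for all $x_0,x_1,p\in X$ there is a path $\rmx\colon[0,1]\to X$ from $x_0$ to $x_1$, not necessarily continuous, such that for all $s\in[0,1]$ and $y\in X$,
\begin{equation}\label{eq:nncc}
d^2(\rmx(s),p)-d^2(\rmx(s),y)\le(1-s)[d^2(x_0,p)-d^2(x_0,y)]+s[d^2(x_1,p)-d^2(x_1,y)]\,.
\end{equation}
Such a path is a \emph{variational c-segment} with base $p$.
\end{definition}

It is proved in \cite{LTV} that this class is stable under products, submetries, Gromov--Hausdorff limits and passage to the Wasserstein space, and that a complete geodesic NNCC space has nonnegative curvature in the sense of Alexandrov. A synthetic definition raises the question of which nonsmooth spaces it admits. Our goal is to answer this question, locally and in finite dimensions.

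A lower curvature bound alone allows very irregular spaces. Singular points can be dense \cite{OS}, a singular edge can be a Cantor set \cite{LN}, and a direction need not be tangent to any geodesic. We show that \eqref{eq:nncc} excludes all of this.

\subsection{The smooth theory}
On a Riemannian manifold, the MTW condition and the convexity of injectivity domains are necessary for the continuity of optimal maps \cite{Loeper,FRV}. That the first implies the second was shown for nonfocal manifolds in \cite{FGR} and in general in the preprint \cite{OAI1}; the companion preprint \cite{OAI2} obtains H\"older continuity of optimal maps. Lee \cite{Lee} derived constraints on the first two derivatives of the curvature at flat planes, and Lebedeva \cite{Leb} showed that nonnegative cross-curvature propagates flatness from an open set. In all these works the metric is smooth by assumption.

\subsection{Quotient spaces}
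The basic singular NNCC spaces are quotients of Euclidean spaces by isometries. More generally, Kapovitch and Lytchak \cite{KL2} showed that the base of a submetry from a Riemannian manifold has positive injectivity radius at each point and is stratified by locally convex manifolds; see \cite{LW} for higher regularity. Their arguments take place in the total space.

The work closest to ours is that of Lebedeva, Petrunin and Zolotov \cite{LPZ}. They introduced a comparison for seven points which, on manifolds, is equivalent to nonnegative cross-curvature together with convexity of injectivity domains. In their final remarks they suggest that singular spaces satisfying this comparison should resemble quotients of manifolds by isometric actions. We establish this picture for NNCC spaces. We do not compare the two conditions on singular spaces.

\subsection{Description of our main results}
Throughout the paper, $X$ is a complete geodesic NNCC space of finite Hausdorff dimension $n$, and $\partial X$ is its boundary as an Alexandrov space. The tangent cone at $p$ splits as $T_p=E_p\times C_p$, where $E_p$ is Euclidean and $C_p$ contains no line. We write $B_r$ for the open ball of radius $r$ about the vertex of $T_p$, and we set
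\[
X_k=\{p\in X\setminus\partial X:\dim E_p=k\}\,.
\]
In particular $X_n$ is the set of regular points.

\begin{theorem}[Structure theorem]\label{thm:main}
Let $p\in X_k$ and let $r>0$ be small enough.
\begin{enumerate}[\normalfont(i)]
\item Any two nonzero vectors of $C_p$ make an angle at most $\pi/2$.
\item Every direction at $p$ is tangent to a minimizing geodesic of length $r$, and $\exp_p$ is a homeomorphism from $B_r$ onto $B(p,r)$.
\item We have $B(p,r)\subset X_k\cup\dots\cup X_n$ and $X_k\cap B(p,r)=\exp_p(E_p\cap B_r)$. The tangent cones at the points of this set are isometric to $T_p$, and the geodesics joining its points lie in $X_k$.
\item The stratum $X_k$ is a $k$-dimensional Riemannian manifold with locally Lipschitz curvature tensor. In harmonic coordinates its metric belongs to $W^{3,m}_{\rm loc}$ for every $m<\infty$, hence to $C^{2,\alpha}$ for every $\alpha<1$.
\end{enumerate}
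\end{theorem}

For instance, the singular points of an NNCC surface without boundary are isolated and have total angle at most $\pi$. By the stability result of \cite{LTV}, the theorem applies to every Gromov--Hausdorff limit of compact NNCC manifolds of bounded dimension, collapsed or not. It also has the following global consequences.

\begin{corollary}\label{cor:main}
The sets $\partial X\cup X_0\cup\dots\cup X_k$ are closed and extremal. In particular the regular set is open. If $\partial X=\emptyset$ and the contact set of two conjugate Kantorovich potentials for $d^2$ is the graph of a bijection $T$, then $T$ preserves every stratum.
\end{corollary}

The boundary cannot be included, because every convex body in $\R^n$ is an NNCC space: (i) fails at an obtuse corner of a polygon and (ii) fails on the boundary of a disc. Nor can the regularity be improved.

\begin{theorem}\label{thm:sharp}
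There is a compact geodesic NNCC space, homeomorphic to a closed disc, whose interior is regular and whose Gauss curvature is not differentiable.
\end{theorem}

In Section \ref{sec:cones} we study the variational c-segments from a point to itself. They define an order on $X$, and a degree argument shows that its minimal elements lie in Euclidean directions. This gives (i). In Section \ref{sec:strata} the same order yields a lower bound for the injectivity radius, and a maximization argument shows that the bound persists along $E_p$. This gives (ii) and (iii). In Section \ref{sec:reg} we deduce (iv) from the convexity in \eqref{eq:nncc}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:example}.

\subsection{Perspectives}
\subsubsection*{Continuity of optimal maps}
We do not know whether optimal maps between densities bounded away from zero and infinity are continuous on every compact finite-dimensional NNCC space. Corollary \ref{cor:main} indicates how they should act on the singular set.

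\subsubsection*{Boundary and infinite dimensions}
Convex bodies suggest that $\partial X$ decomposes into possibly uncountably many smooth faces. Both this question and the structure of infinite-dimensional NNCC spaces require a substitute for the degree argument of Lemma \ref{lem:degree}.

\section{Variational c-segments in Alexandrov spaces}

\subsection{Background}
Geodesics are minimizing. The cone $T_p$ is built over the compact space of directions $\Sigma_p$. We write $|u-w|$ for its distance, $\ip uw=|u||w|\cos\angle(u,w)$, and $u=(u',u'')\in E_p\times C_p$. Let $\log_px\subset T_p$ be the set of initial velocities of the geodesics $[0,1]\to X$ from $p$ to $x$. We set
\[
I(p)=\bigcup_{x\in X}\log_px\,,\qquad h_{p,x}(w)=\max_{u\in\log_px}\ip uw\,.
\]
We use the following standard facts, for which we refer to \cite{BGP,AKP} unless otherwise indicated.
\begin{enumerate}[(A1)]
\item The space $X$ is proper. A vector of $T_p$ lies in $E_p$ if and only if it has an opposite. The set $I(p)$ is closed and its directions are dense in $\Sigma_p$. If $u\in I(p)$ and $0<\lambda<1$, then $\exp_p\lambda u$ is joined to $p$ by a unique geodesic.
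\item The map $\exp_p\colon I(p)\to X$ is $1$-Lipschitz, that is,
\[
D_p(v,w)\coloneqq|v-w|^2-d^2(\exp_pv,\exp_pw)\ge0\,.
\]
It extends to a $1$-Lipschitz map $\gexp_p\colon T_p\to X$. As $r\to0$, uniformly on $B_r$, we have $D_p=o(r^2)$ and $|u-v|=o(r)$ for $u\in\log_p\gexp_pv$. Moreover $\Hc^n(B(p,r))\sim\Hc^n(B_r)$.
\item If $y\to p$ and the directions of geodesics from $p$ to $y$ tend to $\xi$, then
\[
d^2(x,p)-d^2(x,y)=2\,h_{p,x}(\xi)\,d(p,y)+o(d(p,y))\,.
\]
\item The tangent cones at the interior points of a geodesic are isometric \cite{Pet}.
\item The boundary $\partial X$ is closed. Closed balls of $T_p$ about the vertex are Euclidean neighborhood retracts \cite{Per}. If $p\notin\partial X$, then $\Sigma_p$ has nonzero reduced cohomology modulo $2$ in top degree, so it is not contractible \cite{GP}.
\end{enumerate}

Both sides of \eqref{eq:nncc} vanish at $y=p$. By (A3) and the density of geodesic directions, a variational c-segment with base $p$ therefore satisfies
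\begin{equation}\label{eq:first}
h_{p,\rmx(s)}\le(1-s)\,h_{p,x_0}+s\,h_{p,x_1}\qquad\text{on }T_p\,.
\end{equation}

\subsection{Convexity along the Euclidean factor}
On a smooth manifold, the convexity in the next lemma is known from \cite{KM2,LPZ}.

\begin{lemma}\label{lem:convex}
The set $I(p)\cap E_p$ is convex, and $D_p(\cdot,w)$ is convex on it for every $w\in I(p)$.
\end{lemma}
\begin{proof}
Let $a_0,a_1\in I(p)\cap E_p$ and $a_s=(1-s)a_0+sa_1$. We may multiply these vectors by $\lambda<1$ and let $\lambda\to1$ at the end, so we assume that $x_i=\exp_pa_i$ satisfies $\log_px_i=\{a_i\}$. For $u\in\log_p\rmx(s)$, inequality \eqref{eq:first} gives $\ip uw\le\ip{a_s}w$ for all $w\in T_p$. Taking $w\in E_p$ we find $u'=a_s$, and taking $w=u''$ we find $u''=0$. Thus $a_s\in I(p)$ and $\rmx(s)=\exp_pa_s$. For $y=\exp_pw$, the left-hand side of \eqref{eq:nncc} equals $D_p(a_s,w)+2\ip{a_s}w-|w|^2$, and the convexity follows.
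\end{proof}

\section{Tangent cones}\label{sec:cones}

\subsection{An order relation}
A variational c-segment from a point to itself need not be constant. The following relation records where it can go.

\begin{definition}
We write $x\preceq_pz$ if $d^2(z,\cdot)-d^2(x,\cdot)$ attains its maximum over $X$ at $p$. We say that $z$ is \emph{$p$-minimal} if $x\preceq_pz$ implies $x=z$.
\end{definition}

The relation $x\preceq_pz$ is exactly \eqref{eq:nncc} with $x_0=x_1=z$ and $\rmx(s)=x$. It is transitive, it is closed in $(x,z,p)$, and it implies $h_{p,x}\le h_{p,z}$. Comparing the values at $x$ and at $p$ gives
\[
d^2(p,x)+d^2(x,z)\le d^2(p,z)\,.
\]
Hence a point of $\{x:x\preceq_pz\}$ nearest to $p$ is $p$-minimal.

\begin{lemma}[Shortening]\label{lem:short}
If two geodesics from $p$ to $z$ make an angle at least $\eps$ at $p$, then there is $x\preceq_pz$ with $d(p,x)\le\frac12(1+\cos\frac\eps2)\,d(p,z)$.
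\end{lemma}
\begin{proof}
Let $u_0,u_1$ be their initial velocities. For $\lambda<1$, let $x_\lambda$ be the point at time $1/2$ on a variational c-segment from $\exp_p\lambda u_0$ to $\exp_p\lambda u_1$ with base $p$. If $u\in\log_px_\lambda$, then \eqref{eq:first} gives $|u|^2\le\frac\lambda2(\ip{u_0}u+\ip{u_1}u)$. One of the two angles is at least $\eps/2$, so $x_\lambda$ satisfies the required bound. Any limit point $x$ as $\lambda\to1$ satisfies $x\preceq_pz$.
\end{proof}

\subsection{Minimal points}
The next lemma holds in any finite-dimensional Alexandrov space of nonnegative curvature. It is a variant of the classical degree argument for extending geodesics.

\begin{lemma}\label{lem:degree}
Let $p\notin\partial X$ and $x\ne p$. Let $\theta(y)$ be the largest angle at $y$ between two geodesics from $y$ to $x$. If $\sup_{B(p,r)}\theta\to0$ as $r\to0$, then $\log_px$ is a single vector, which lies in $E_p$.
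\end{lemma}
\begin{proof}
The geodesic from $p$ to $x$ is unique since $\theta(p)=0$. Let $t>0$ be small; below, $o(1)$ refers to $t\to0$ and is uniform. For $(v,s)\in\overline B_3\times[0,1]$, choose a geodesic from $y=\gexp_p(tv)$ to $x$, let $y_s$ be its point at distance $ts$ from $y$, and choose
\[
\psi(v,s)\in t^{-1}\log_py_s\subset\overline B_4\,.
\]
By (A2), $|\psi(v,s)-v|\le s+o(1)$. Limits of geodesics are geodesics, and two geodesics from $y$ to $x$ stay within $t\theta(y)$ of each other up to length $t$. So each $(v,s)$ has a neighborhood on which the oscillation of $\psi$ is $o(1)$. Embed $\overline B_4$ as a neighborhood retract in a Euclidean space, average $\psi$ with a partition of unity subordinate to these neighborhoods, and retract. We obtain a continuous map $\phi\colon\overline B_3\times[0,1]\to T_p$ with $|\phi-\psi|=o(1)$.

On $\partial B_3\times[0,1]$ the map $\phi$ avoids the vertex. On $\partial B_3\times\{0\}$ it is uniformly close to the inclusion, hence homotopic to it in $T_p\setminus\{0\}$. If $\phi(\cdot,1)$ avoided the vertex on all of $\overline B_3$, the homotopy equivalence $\partial B_3\hookrightarrow T_p\setminus\{0\}$ would be null-homotopic, contrary to (A5).

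Thus for some $v$ we have $d(y_1,p)=o(t)$. The corresponding point $y$ satisfies $d(p,y)=t+o(t)$ and $d(x,y)=d(x,p)+t+o(t)$. By (A3), any limit of the directions from $p$ to $y$ is opposite to $\log_px$.
\end{proof}

\begin{proposition}\label{prop:minimal}
If $p\notin\partial X$ and $x$ is $p$-minimal, then $\log_px$ is a single vector, which lies in $E_p$.
\end{proposition}
\begin{proof}
We may assume $x\neq p$. Suppose that $y_i\to p$ and $\theta(y_i)\ge\eps>0$. Lemma \ref{lem:short} gives $x_i\preceq_{y_i}x$ with $d(y_i,x_i)\le\frac12(1+\cos\frac\eps2)\,d(y_i,x)$. A limit point $x'$ satisfies $x'\preceq_px$ and $x'\ne x$, which is impossible. So Lemma \ref{lem:degree} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $z$ be such that $\log_pz=\{u\}$, and let $x\preceq_pz$ be $p$-minimal. Then $\log_px\subset E_p$, so $h_{p,x}$ vanishes on $C_p$. From $h_{p,x}\le h_{p,z}$ we get $\ip{u''}w\ge0$ for all $w\in C_p$. The directions of such vectors $u$ are dense in $\Sigma_p$ by (A1).
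\end{proof}

\section{Injectivity radius and strata}\label{sec:strata}

\subsection{The injectivity radius}
Define
\[
\rho(p)=\inf_{\xi\in\Sigma_p}\ \sup_{u\in I(p)}\ip\xi u\,,\qquad \iota(p)=\min\{\rho(p),d(p,\partial X)\}\,.
\]
Finitely many geodesic directions form a $\pi/3$-net of $\Sigma_p$, so $\rho(p)>0$. The next result therefore contains Theorem \ref{thm:main}(ii).

\begin{proposition}\label{prop:inj}
Let $p\notin\partial X$. If $d(p,y)<\iota(p)$, then $\log_yp$ is a single vector, which lies in $E_y$. Every geodesic issuing from $p$ extends to any length $R<\iota(p)$, and $\exp_p$ is a homeomorphism from $B_{\iota(p)}$ onto $B(p,\iota(p))$.
\end{proposition}
\begin{proof}
We first show that $p$ is $y$-minimal. Suppose that $x\preceq_yp$ with $x\ne p$, and let $v\in\log_px$. The function $d^2(p,\cdot)-d^2(x,\cdot)$ is maximal at $y$. By the triangle inequality its value there is at most $2|v|\,d(p,y)-|v|^2$. By (A2) its value at $\exp_pu$ is at least $2\ip vu-|v|^2$. Hence $\ip vu\le|v|\,d(p,y)$ for all $u\in I(p)$, contrary to $d(p,y)<\rho(p)$. The first assertion now follows from Proposition \ref{prop:minimal}.

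Let $0<d(p,y)<R<\iota(p)$ and $0<\eps<1$, and maximize $d(p,\cdot)-(1-\eps)d(y,\cdot)$ on $\overline B(p,R)$. The maximum is not attained at $p$. It is not attained at any other point of $B(p,R)$, since there the direction to $p$ has an opposite, along which $d(p,\cdot)$ increases at unit rate. So some $y_\eps$ with $d(p,y_\eps)=R$ satisfies $R-d(p,y)\ge(1-\eps)d(y,y_\eps)$. Letting $\eps\to0$ we extend the geodesic from $p$ to $y$ to length $R$.

By (A1), $I(p)$ contains $\overline B_R$. On this compact ball $\exp_p$ is a continuous bijection onto $\overline B(p,R)$.
\end{proof}

\subsection{Persistence along the Euclidean factor}
The function $\iota$ tends to zero as one approaches a singular point from the regular set. The key to the stratification is that it stays bounded below in the Euclidean directions.

\begin{proposition}\label{prop:persist}
For every $p\notin\partial X$ there is $\tau>0$ such that $\iota\ge10\tau$ on $N\coloneqq\exp_p(E_p\cap B_\tau)$.
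\end{proposition}
\begin{proof}
Let $0<r<\iota(p)/2$ be small; below, $o(\cdot)$ refers to $r\to0$. Let $\mu$ be the normalized restriction of $\Hc^n$ to $B(p,r)$, and set
\[
f(y)=\frac12\int d^2(y,w)\,d\mu(w)\,.
\]

\emph{Step 1: $\rho$ is large where $f$ is almost maximal.}
Let $y\in B(p,r)$ and $\xi\in\Sigma_y$. By Bishop's comparison in $\Sigma_y$, the set $\{u\in T_y:|u|\le2r,\ |\ip u\xi|\le\sigma\}$ has measure at most $C(n)\sigma r^{n-1}$. Since $\exp_y$ is $1$-Lipschitz, there is $c\in(0,1)$, independent of $r$, $y$ and $\xi$, such that
\[
\mu\{w:|h_{y,w}(\xi)|\le4\lambda\}\le\tfrac12\,,\qquad\lambda\coloneqq cr\,.
\]
In particular $\int|h_{y,w}(\xi)|\,d\mu(w)\ge2\lambda$. Suppose now that $y$ is a local maximum of $f-\lambda d(q,\cdot)$ for some $q\in X$. Then (A3) gives $\int h_{y,w}(\xi)\,d\mu(w)\ge-\lambda$. The positive part of $h_{y,w}(\xi)$ thus has integral at least $\lambda/2$, for every $\xi$. Setting $\tau=\lambda/20$, we conclude that
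\begin{equation}\label{eq:pole}
\iota(y)\ge10\tau\,.
\end{equation}

\emph{Step 2: $f$ is almost constant along $E_p$.}
Let $\tilde\mu$ be the image of $\mu$ under $\log_p$. By (A2) it is within $o(1)$ in total variation of the uniform probability measure on $B_r$. By symmetry, $\bar u\coloneqq\int u'\,d\tilde\mu(u)=o(r)$. For $v\in B_r$ we have
\begin{equation}\label{eq:f}
f(\exp_pv)=f(p)+\tfrac12|v|^2-\ip{v'}{\bar u}-\int\Big(\ip{v''}{u''}+\tfrac12D_p(v,u)\Big)\,d\tilde\mu(u)\,.
\end{equation}
For $|u|\le r$, the function $D_p(\cdot,u)$ is convex and of size $o(r^2)$ on $E_p\cap\overline B_r$, by Lemma \ref{lem:convex} and (A2). It is therefore $o(r)$-Lipschitz on $E_p\cap\overline B_{r/2}$. Consequently, for $a,b\in E_p\cap\overline B_{2\tau}$,
\begin{equation}\label{eq:lip}
|f(\exp_pa)-f(\exp_pb)|\le(2\tau+o(r))|a-b|\,,\qquad|a-b|\le4\,d(\exp_pa,\exp_pb)\,.
\end{equation}
For the second inequality take $u=r(a-b)/|a-b|$. The difference $d^2(\exp_pb,\exp_pu)-d^2(\exp_pa,\exp_pu)$ is at least $(r-o(r))|a-b|$ and at most $3r\,d(\exp_pa,\exp_pb)$.

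\emph{Step 3: conclusion.}
Let $q=\exp_pa$ with $a\in E_p\cap B_\tau$, and let $y$ maximize $f-\lambda d(q,\cdot)$ on $\overline B(p,2\tau)$. By \eqref{eq:f}, the value at $q$ is at least $f(p)-o(r^2)$. The integral in \eqref{eq:f} is nonnegative by Theorem \ref{thm:main}(i), so the values on the sphere of radius $2\tau$ are at most
\[
f(p)+2\tau^2+o(r^2)-\lambda\tau=f(p)-18\tau^2+o(r^2)\,.
\]
For small $r$ the point $y$ is thus interior, and \eqref{eq:pole} holds. By Proposition \ref{prop:inj} applied at $y$, we have $y=\exp_pb$ with $b\in E_p\cap B_{2\tau}$. Now \eqref{eq:lip} gives
\[
20\tau\,d(q,y)\le f(y)-f(q)\le(8\tau+o(r))\,d(q,y)\,.
\]
Hence $y=q$, and $\iota(q)\ge10\tau$.
\end{proof}

\subsection{The strata}

\begin{proposition}\label{prop:strata}
Let $p\in X_k$, and let $\tau$ and $N$ be as in Proposition \ref{prop:persist}. The tangent cones at the points of $N$ are isometric to $T_p$. If $y\in B(p,\tau/2)$, then $\dim E_y\ge k$, with equality if and only if $y\in N$. In that case
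\begin{equation}\label{eq:chart}
\exp_y(E_y\cap B_{\tau/2})=N\cap B(y,\tau/2)\,.
\end{equation}
\end{proposition}
\begin{proof}
If $q\in N$, the geodesic from $p$ to $q$ extends beyond either endpoint by Proposition \ref{prop:inj}. So $T_q$ and $T_p$ are isometric by (A4).

Let $y\in B(p,\tau/2)$. Proposition \ref{prop:inj}, applied at each $q\in N$, shows that $\log_y$ is single-valued on $N$ with values in $E_y$. It is injective, and it is continuous by uniqueness of geodesics. As $N$ is a topological $k$-manifold, invariance of domain gives $\dim E_y\ge k$.

Suppose that $\dim E_y=k$. Then $\log_yN$ is open in $E_y$. It is also relatively closed in $E_y\cap B_{\tau/2}$, because $\overline N\setminus N$ lies at distance $\tau$ from $p$. Since it contains $\log_yp\in B_{\tau/2}$, it contains all of $E_y\cap B_{\tau/2}$. This proves \eqref{eq:chart}, and in particular $y\in N$.
\end{proof}

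Theorem \ref{thm:main}(iii) follows, for any $r\le\tau/4$.

\begin{proof}[Proof of Corollary \ref{cor:main}]
The set $F=\partial X\cup X_0\cup\dots\cup X_k$ is closed by Theorem \ref{thm:main}(iii). To be extremal \cite{PP} means that $h_{p,z}\ge0$ whenever $z\notin F$ and the restriction of $d(z,\cdot)$ to $F$ has a local minimum at $p$. If $p\in\partial X$ this holds because the boundary is extremal \cite{PP}. Otherwise $F$ contains $\exp_p(E_p\cap B_r)$, so $h_{p,z}\le0$ on $E_p$ by (A3). Then $\log_pz\subset C_p$, and Theorem \ref{thm:main}(i) gives $h_{p,z}\ge0$.

Let now $\varphi$ be a Kantorovich potential. A pair $(p,z)$ is in the contact set when $p$ minimizes $d^2(\cdot,z)-\varphi$. If moreover $x\preceq_pz$, then $p$ also minimizes $d^2(\cdot,x)-\varphi$. Hence $T(p)$ is $p$-minimal, and the geodesic from $p$ to $T(p)$ starts in $E_p$. If $p\in X_k$, the interior of this geodesic lies in $X_k$ by Theorem \ref{thm:main}(iii) and (A4). Thus $\dim E_{T(p)}\le k$. The same argument for $T^{-1}$ gives equality.
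\end{proof}

\section{Regularity of the strata}\label{sec:reg}

We fix $p\in X_k$ with $k\ge2$, the other cases being trivial. With $\tau$ and $N$ as above, set $U=N\cap B(p,\tau/2)$ and $a=\tau/5$. For $y\in U$, all tangent vectors are now taken in $E_y$. On $\overline B_{2a}\times\overline B_{2a}$ the function $D_y$ is convex in each variable, by Lemma \ref{lem:convex}. Moreover $\iota(\exp_yv)\ge10\tau$ by \eqref{eq:chart}, so the geodesic from $\exp_yv$ to $y$ extends, and
\begin{equation}\label{eq:opp}
d(\exp_yv,\exp_y(-v))=2|v|\qquad\text{for }|v|\le2a\,.
\end{equation}

\subsection{An upper curvature bound}

\begin{lemma}\label{lem:upper}
If $y\in U$, $|v|\le a$ and $|w|\le a/2$, then $D_y(v,w)\le4a^{-2}|v\wedge w|^2$.
\end{lemma}
\begin{proof}
Suppose first that $a\le|v|\le2a$, and let $\ell$ be the distance from $w$ to the line $\R v$. By \eqref{eq:opp} and (A2), $d(\exp_yv,\exp_yw)\ge2|v|-|v+w|$. Since $|w|\le|v|/2$,
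\[
|v-w|-d(\exp_yv,\exp_yw)\le|v-w|+|v+w|-2|v|\le\frac{4\ell^2}{3|v|}\,.
\]
Multiplying by $2|v-w|\le3|v|$ gives $D_y(v,w)\le4\ell^2\le4a^{-2}|v\wedge w|^2$.

If now $|v|\le a$ and $w\neq 0$, let $v^\perp$ be the component of $v$ orthogonal to $w$. Then $v$ is a convex combination of $v_\pm=v^\perp\pm a\,w/|w|$. We have $a\le|v_\pm|\le2a$ and $v_\pm\wedge w=v\wedge w$, and we conclude by convexity.
\end{proof}

On the unit sphere, consider a hinge with sides $\alpha,\beta\le1/2$ and angle $\gamma$. Since $(\arccos^2)''\ge2/3$, the square of its third side is at most the Euclidean value minus $\frac13\sin^2\alpha\sin^2\beta\sin^2\gamma$, and this correction is at least $\frac14\alpha^2\beta^2\sin^2\gamma$. Lemma \ref{lem:upper} thus says that the angles of small triangles in $U$ are at most their comparison angles in curvature $16a^{-2}$. So $U$ is locally $\operatorname{CAT}(16a^{-2})$. It is also locally convex in $X$, hence nonnegatively curved. We may apply the following result.

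\begin{theorem}[Nikolaev, see \cite{BN,KL1}]\label{thm:nik}
Consider a topological manifold without boundary, with a length metric whose curvature is locally bounded above and below in the sense of Alexandrov. Its harmonic coordinates form a $C^{3,\alpha}$ atlas. In these coordinates the distance is induced by a Riemannian metric $g$ of class $W^{2,m}_{\rm loc}$ for every $m<\infty$, whose curvature tensor $R$ is locally bounded.
\end{theorem}

\subsection{Lipschitz continuity of the curvature}
We work near $p$ in a harmonic chart, and let $g_i$ be mollifications of $g$. They converge to $g$ in $W^{2,m}$ and in $C^1$. The components $R_{abcd}$ are the sum of a constant-coefficient linear expression in $\partial^2g$ and a continuous function of $(g,\partial g)$. Hence the curvatures of the $g_i$ are uniformly bounded and converge to $R$ in $L^1$. By \cite{CGT} their injectivity radii are locally bounded below, and their exponential maps are uniformly bi-Lipschitz on a fixed ball. Since geodesics of $g$ do not branch, the geodesic flows and parallel transports of $g_i$ converge uniformly to those of $g$. In particular the geodesic flow of $g$ preserves the Liouville measure.

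For a unit vector $e$ at $y$, let $\bR_{y,e}(t)$ be the operator $R(\cdot,\dot\gamma)\dot\gamma$ along $\gamma(t)=\exp_yte$, read in $E_y$ by parallel transport. For almost every $(y,e)$ it is a bounded measurable function of $t$. For small $s$, let $J$ solve $J''(\sigma)+s^2\bR_{y,e}(\sigma s)J(\sigma)=0$ with $J(0)=\operatorname{Id}$ and $J(1)=0$, and set
\begin{equation}\label{eq:Q}
\bQ_{y,e}(s)=\int_0^1(1-\sigma)\,\bR_{y,e}(\sigma s)J(\sigma)\,d\sigma=\int_0^1(1-\sigma)^2\,\bR_{y,e}(\sigma s)\,d\sigma+O(s^2)\,.
\end{equation}

\begin{lemma}\label{lem:Q}
For almost every $(y,e)$, the function $\bQ_{y,e}$ agrees for small $s\ne0$ with a function $\bQ$ on $(-a,a)$ such that $0\le\bQ\le4a^{-2}$ and
\begin{equation}\label{eq:Qconv}
s\longmapsto\ip{\bQ(s)(w+s\zeta)}{w+s\zeta}\quad\text{is convex for all }w,\zeta\in E_y\,.
\end{equation}
\end{lemma}
\begin{proof}
For a smooth metric, the Hessian of $\frac12d^2(\cdot,\exp_yse)$ at $y$ is $-J'(0)=\operatorname{Id}-s^2\bQ_{y,e}(s)$. Apply this to $g_i$ and change variables from $(y,se)$ to $(y,\exp_yse)$. The right-hand sides are bounded and converge in $L^1$, while the Hessians converge as distributions. So $d^2$ is $C^{1,1}$ in each variable near the diagonal, and the formula holds for $g$ almost everywhere. In other words, for almost every $y$ and almost every small $v=se$,
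\[
\lim_{t\to0}t^{-2}D_y(v,t\xi)=s^2\ip{\bQ_{y,e}(s)\xi}\xi\qquad\text{for all }\xi\,.
\]
More generally, for almost every $y$, the limit exists and is a quadratic form in $\xi$ for almost every $v\in B_a$, since $d^2(\cdot,\exp_yv)$ is semiconcave.

The functions $v\mapsto t^{-2}D_y(v,t\xi)$ are convex, and uniformly bounded by Lemma \ref{lem:upper}. They therefore converge for every $v\in B_a$, to $\ip{\beta_y(v)\xi}\xi$ say. The symmetric operator $\beta_y(v)$ is convex and continuous in $v$, and Lemma \ref{lem:upper} gives
\[
0\le\beta_y(v)\le4a^{-2}|v|^2\,,\qquad\beta_y(v)v=0\,.
\]
Set $\bQ(s)=s^{-2}\beta_y(se)$. By continuity in $s$, it agrees with $\bQ_{y,e}(s)$ for almost every $e$ and all small $s\ne0$.

Consider the segment $v_\eps(s)=se+\eps(w+s\zeta)$. As $\beta_y(v_\eps)v_\eps=0$, we have for $s\ne0$
\[
\eps^{-2}\ip{\beta_y(v_\eps(s))e}e=s^{-2}\ip{\beta_y(v_\eps(s))(w+s\zeta)}{w+s\zeta}\,.
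\]
The left-hand side is convex in $s$. Letting $\eps\to0$ gives the convexity inequality for any three nonzero values of $s$. The limit thus extends across $s=0$ as a convex function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
Take $\zeta=0$ in \eqref{eq:Qconv}. A bounded convex function is Lipschitz in the interior of its domain, so $\|\bQ_{y,e}(s)-\bQ_{y,e}(-s)\|\le16a^{-3}|s|$.

Consider the bundle of triples $(y,e,w)$ with $e,w\in E_y$, with its natural measure. Let $\Phi_t$ be the flow which moves $(y,e)$ by the geodesic flow and $w$ by parallel transport. It preserves the measure, and its generator $\mathcal G$ has continuous coefficients. Set $P=R_y(w,e,e,w)$. By \eqref{eq:Q} and homogeneity in $e$ and $w$,
\[
\Big|\int_0^1(1-\sigma)^2\,\big(P\circ\Phi_{\sigma s}-P\circ\Phi_{-\sigma s}\big)\,d\sigma\Big|\le C|s|
\]
almost everywhere on compact sets. Multiply by a test function $\varphi$, integrate, transfer the flow to $\varphi$, divide by $s$ and let $s\to0$. We obtain $|\int P\,\mathcal G\varphi|\le C\int|\varphi|$.

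Let $\nabla R$ denote the distribution $\partial R+\Gamma*R$, which is the limit of the corresponding tensors of $g_i$. For the $g_i$, and hence for $g$, we have $\mathcal GP=(\nabla_eR)(w,e,e,w)$. This polynomial in $(e,w)$ therefore has locally bounded coefficients.

These coefficients determine $\nabla R$ linearly, by a classical argument. Let $S$ be a tensor with the symmetries of $\nabla R$, including the Bianchi identities, such that $S(w,e,e,w;e)=0$ for all $e,w$. Polarizing in $e$, and then exchanging $e$ and $w$, gives
\[
S(w,e,e,w;z)=2S(z,w,e,w;e)=2S(e,z,e,w;w)\,.
\]
The second Bianchi identity then yields $S(w,e,e,w;z)=0$, so $S=0$.

Thus $\nabla R$ is locally bounded and $R$ is locally Lipschitz. In harmonic coordinates, $g^{ab}\partial_a\partial_bg+2\operatorname{Ric}$ is a smooth function of $(g,\partial g)$. So $g^{ab}\partial_a\partial_bg\in W^{1,m}_{\rm loc}$, and $g\in W^{3,m}_{\rm loc}$ by elliptic regularity.
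\end{proof}

The full strength of \eqref{eq:Qconv} gives a one-sided bound on one more derivative. For smooth metrics, its coefficients can also be read off Lee's expansion \cite{Lee}.

\begin{proposition}\label{prop:ineq}
Along every unit speed geodesic of a stratum, and for all parallel fields $w,\zeta$ tangent to it, we have in the sense of distributions
\[
\ip{\bR''w}w+10\ip{\bR'w}\zeta+20\ip{\bR\zeta}\zeta+\tfrac43|\bR w|^2\ge0\,.
\]
\end{proposition}
\begin{proof}
Since $R$ is continuous, \eqref{eq:Qconv} holds at every $(y,e)$. At the point of parameter $t$,
\[
\bQ(s)=\int_0^1(1-\sigma)^2\,\bR(t+\sigma s)\,d\sigma+\frac{s^2}{45}\,\bR(t)^2+O(s^3)\,.
\]
Take the second difference of \eqref{eq:Qconv} at $-s,0,s$, divide by $s^2$, integrate against a nonnegative test function of $t$ and let $s\to0$. The limit is $1/30$ of the stated expression.
\end{proof}

\section{Optimality of the regularity}\label{sec:example}

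Proposition \ref{prop:ineq} allows the curvature to have convex corners. We show that they occur. On a smooth surface with Gauss curvature $K$, set
\[
\mathcal L(e,\zeta)=\nabla^2K(e,e)+10\,\zeta\,dK(e)+20\,\zeta^2K\,,\qquad\zeta\in\R\,.
\]
As above, $\operatorname{Id}-\beta_x(v)$ is the Hessian of $\frac12d^2(\cdot,\exp_xv)$ at $x$. Delano\"e and Ge \cite{DG} proved the convexity of $\beta_x$ when $K$ is $C^2$-close to $1$. We need a criterion which puts no upper bound on $\nabla^2K$.

\begin{lemma}\label{lem:surface}
There is a universal constant $A_0$ with the following property. Let $r_0\le1/2$ be less than the injectivity radius at $x$. If $0\le K\le2$ and $\mathcal L(e,\zeta)\ge A_0|e|^2$ on $B(x,r_0)$, then $F(v)=\ip{\beta_x(v)\xi}\xi$ is convex on $B_{r_0}$ for every $\xi$.
\end{lemma}
\begin{proof}
Use polar coordinates $(r,\theta)$ for $v$. Along the unit speed geodesic in the direction $\theta$, let $(e_1,e_2)$ be the tangent and normal vectors and let $\kappa=dK(e_2)$. Primes denote derivatives in the arclength $t$, and integrals are over $[0,r]$. Let $Y$ and $J$ solve the scalar Jacobi equation with $Y(0)=J(r)=0$ and $Y'(0)=J(0)=1$. Set $Y_1=Y(r)$ and $G=YJ$. Then
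\[
F=r\,b\,\sigma^2\,,\qquad b=\frac1r+J'(0)=\int\big(Y^{-2}-t^{-2}\big)\,,
\]
where $\sigma(\theta)$ is the normal component of $\xi$.

The function $\chi=Y_\theta/Y$ satisfies $(Y^2\chi')'=-Y^2K_\theta$ and $(Y^2\chi_\theta')'=-Y^2(K_{\theta\theta}+2\chi'^2)$. Here $K_\theta=Y\kappa$ and $K_{\theta\theta}=Y^2\nabla^2K(e_2,e_2)+Y\chi\kappa-YY'K'$. Integrating by parts with $(J/Y)'=-Y^{-2}$, we find
\begin{gather*}
b_\theta=\int\kappa YJ^2\,,\qquad b_{r\theta}=\frac2{Y_1^2}\int\kappa Y^2J\,,\\
b_{\theta\theta}=\int G^2\,\nabla^2K(e_2,e_2)+\int K\,(YY'J^2)'+3\int\Big(J^2\chi'^2+\frac{\chi^2}{Y^2}\Big)\,.
\end{gather*}
Given $\eta=\alpha_1\partial_r+\alpha_2\partial_\theta$, put $\omega=\alpha_2\sigma$, $u_0=\alpha_2\sigma_\theta$ and $u_1=\alpha_1\sigma/Y_1$. Introduce the Jacobi fields $u=u_0J+u_1Y/Y_1$ and $\nu=-u_0J+u_1Y/Y_1$. Using $\sigma_{\theta\theta}=-\sigma$ we get
\begin{equation}\label{eq:hess}
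\frac1r\nabla^2F(\eta,\eta)=\mathcal R+4\omega\int\kappa Gu+\omega^2(b_{\theta\theta}-b+rb_r)\,,
\end{equation}
where
\[
\mathcal R=2u_0^2\,b+2u_1^2\Big(\frac1r-\frac{Y'(r)}{Y_1}\Big)+4u_0u_1\Big(\frac1{Y_1}-\frac{Y_1}{r^2}\Big)\,.
\]
On the other hand $u=2G\nu'-G'\nu$ and $2GG''=G'^2-1-4KG^2$. As $G$ vanishes at both ends, integration by parts gives
\begin{multline}\label{eq:L}
\int G^2\,\mathcal L(\nu e_1+\omega e_2,\nu')=\omega^2\int G^2\,\nabla^2K(e_2,e_2)+4\omega\int\kappa Gu\\
+\int K\Big(2u^2+\frac{4u_0u_1G}{Y_1}+4KG^2\nu^2\Big)\,.
\end{multline}

Subtract \eqref{eq:L} from \eqref{eq:hess} and discard the nonnegative term containing $\chi$. No derivative of $K$ remains. With $\bar Y=t/r$ and $\bar J=1-t/r$, we have up to errors $O(r^3)$
\[
b=\int K\bar J^2\,,\qquad\frac1r-\frac{Y'(r)}{Y_1}=\int K\bar Y^2\,,\qquad\frac1{Y_1}-\frac{Y_1}{r^2}=rb_r=2\int K\bar Y\bar J\,.
\]
Also $(YY'J^2)'=\bar J^2-2\bar Y\bar J+O(r^2)$. The terms linear in $K$ cancel, and we are left with
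\[
\frac1r\nabla^2F(\eta,\eta)\ge A_0\int G^2(\nu^2+\omega^2)-Cr^3(u_0^2+u_1^2+\omega^2)\,.
\]
The integral is at least $C^{-1}r^3(u_0^2+u_1^2+\omega^2)$, and the constants are universal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $A=A_0+12$. For $0\le\eps\le1/A$, let $g_\eps$ be the rotationally symmetric metric on the disc of radius $1/A$, with center $p$, whose curvature at distance $r$ from $p$ is
\[
K_\eps=1+\sqrt{r^2+\eps^2}+Ar^2\,.
\]
For $\eps>0$ it is smooth, with $1\le K_\eps\le2$, $|dK_\eps|\le3$ and $\nabla^2K_\eps\ge A\,g_\eps$. Hence $\mathcal L(e,\zeta)\ge(A-12)|e|^2$. By Lemma \ref{lem:surface}, $\beta_x$ is convex on a ball of fixed radius for all $x$ near $p$, uniformly in $\eps$.

Let $Z_\eps=\overline B(p,\delta)$, with $\delta$ small and independent of $\eps$. Given $x_0,x_1,q\in Z_\eps$, write $x_i=\exp_qv_i$ and set $\rmx(s)=\exp_q((1-s)v_0+sv_1)$. Following \cite{KM2}, fix $s$, write $x=\rmx(s)$ and $y=\exp_xw$, and consider
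\[
\Xi(w)=\frac12\frac{d^2}{ds^2}\big[d^2(\rmx(s),q)-d^2(\rmx(s),y)\big]\,.
\]
It is the sum of the convex function $F(w)=\ip{\beta_x(w)\dot\rmx}{\dot\rmx}\ge0$ and an affine function. It vanishes together with its gradient at $u=\log_xq$, because $\log_q\rmx(s)$ is affine in $s$. Therefore, for $y\in Z_\eps$,
\[
0\le\Xi(w)\le F(w)+F(2u-w)\le C\delta^2|v_1-v_0|^2\,.
\]
The lower bound gives \eqref{eq:nncc}. The upper bound with $y=p$ shows that $d^2(\rmx(s),p)$ is convex when $C\delta^2\le1$, so the path stays in $Z_\eps$. Taking $q=x_0$ shows that $Z_\eps$ is geodesic.

As $\eps\to0$ the NNCC spaces $Z_\eps$ converge to $Z_0$ in the Gromov--Hausdorff sense. So $Z_0$ is a geodesic NNCC space by \cite[Section 2.4]{LTV}. Along a geodesic through $p$ its curvature is $1+|t|+At^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKP} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, AMS, 2024.

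\bibitem{BN} V.~N. Berestovskij and I.~G. Nikolaev, \emph{Multidimensional generalized Riemannian spaces}, in Geometry IV, Encyclopaedia Math. Sci. 70, Springer, 1993.

\bibitem{BGP} Yu.~Burago, M.~Gromov and G.~Perelman, \emph{A.~D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem{DG} Ph.~Delano\"e and Y.~Ge, \emph{Locally nearly spherical surfaces are almost-positively $c$-curved}, arXiv:1009.3586.

\bibitem{FGR} A.~Figalli, T.~Gallou\"et and L.~Rifford, \emph{On the convexity of injectivity domains on nonfocal manifolds}, SIAM J. Math. Anal. 47 (2015).

\bibitem{FRV} A.~Figalli, L.~Rifford and C.~Villani, \emph{Necessary and sufficient conditions for continuity of optimal transport maps on Riemannian manifolds}, Tohoku Math. J. 63 (2011).

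\bibitem{GP} K.~Grove and P.~Petersen, \emph{A radius sphere theorem}, Invent. Math. 112 (1993).

\bibitem{KL1} V.~Kapovitch and A.~Lytchak, \emph{Remarks on manifolds with two sided curvature bounds}, arXiv:2101.03050.

\bibitem{KL2} V.~Kapovitch and A.~Lytchak, \emph{The structure of submetries}, Geom. Topol. 26 (2022).

\bibitem{KM1} Y.-H. Kim and R.~J. McCann, \emph{Continuity, curvature, and the general covariance of optimal transportation}, J. Eur. Math. Soc. 12 (2010).

\bibitem{KM2} Y.-H. Kim and R.~J. McCann, \emph{Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular)}, J. Reine Angew. Math. 664 (2012).

\bibitem{Leb} N.~Lebedeva, \emph{On open flat sets in spaces with bipolar comparison}, arXiv:1807.02708.

\bibitem{LPZ} N.~Lebedeva, A.~Petrunin and V.~Zolotov, \emph{Bipolar comparison}, Geom. Funct. Anal. 29 (2019).

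\bibitem{Lee} P.~W.~Y. Lee, \emph{New computable necessary conditions for the regularity theory of optimal transportation}, arXiv:0912.4795.

\bibitem{LTV} F.~L\'eger, G.~Todeschi and F.-X. Vialard, \emph{Nonnegative cross-curvature in infinite dimensions: synthetic definition and spaces of measures}, arXiv:2409.18112.

\bibitem{LN} N.~Li and A.~Naber, \emph{Quantitative estimates on the singular sets of Alexandrov spaces}, Peking Math. J. 3 (2020).

\bibitem{Loeper} G.~Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009).

\bibitem{LW} A.~Lytchak and B.~Wilking, \emph{Smoothness of submetries}, arXiv:2411.15324.

\bibitem{MTW} X.-N. Ma, N.~S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{OAI1} OpenAI, \emph{Global support and convex injectivity domains under weak MTW}, preprint, github.com/openai/math, 2026.

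\bibitem{OAI2} OpenAI, \emph{Uniform bi-H\"older transport from weak MTW}, preprint, github.com/openai/math, 2026.

\bibitem{OS} Y.~Otsu and T.~Shioya, \emph{The Riemannian structure of Alexandrov spaces}, J. Differential Geom. 39 (1994).

\bibitem{Per} G.~Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. 5 (1994).

\bibitem{PP} G.~Perelman and A.~Petrunin, \emph{Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem}, St. Petersburg Math. J. 5 (1994).

\bibitem{Pet} A.~Petrunin, \emph{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. 8 (1998).

\end{thebibliography}

\end{document}
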